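\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\dt}{\partial_t}
\newcommand{\dta}{\partial_\tau}
\newcommand{\dtan}{\partial_{\rm tan}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\gr}{{\mathtt g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\zw}{\zeta_{\rm w}}
\newcommand{\wi}{w_{\rm i}}
\newcommand{\ap}{{\rm a}}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}

\begin{document}

\title[The water entry problem in shallow water]{Formation and propagation of the contact line for the $2D$ nonlinear shallow water equations: the water entry problem}
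\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A solid body hits a layer of water governed by the nonlinear shallow water equations in horizontal dimension $d=2$. We prove that after a nondegenerate first contact the flow has a unique piecewise smooth continuation. The body may move freely, and neither symmetry nor irrotationality is assumed. The wetted region opens from a point as an explicit ellipse and is bounded by a hydraulic jump attached to the hull. We also prove local existence, uniqueness and a continuation criterion for such contact lines with arbitrary shape and jump height. Finally, we justify Wagner's approximation, on arbitrary bounded intervals of its time variable, for every smooth convex hull with a nondegenerate lowest point. The proofs rest on a reformulation in which incompressibility becomes a wave equation on the contact line, damped by a Dirichlet-to-Neumann map, and on a power series expansion at the impact point.
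\end{abstract}
\maketitle

\noindent{\bf MSC:} 35R35, 35L67, 74F10

\noindent{\bf Keywords:} Wave-structure interactions; moving contact lines; water entry; congested flows.

\section{Introduction}
\subsection{General setting}
Some of the most severe loads on ships and offshore structures occur when a dry part of the structure meets the water, because a hull falls back on the sea or a wave reaches a deck. A contact line is then created from a single point, and it initially spreads with infinite speed. Since Wagner \cite{Wagner}, this stage has been computed by linearizing the flow while keeping the wetted region as an unknown, which leads to a variational inequality \cite{HOW}. For thin layers, a nonlinear theory was developed by Korobkin \cite{Korobkin1,Korobkin2} and related to Wagner's by Howison, Ockendon and Oliver \cite{HOO}. These works proceed by formal asymptotics and explicit solutions. The rigorous nonlinear results that we know of concern self-similar flows, such as the entry of a wedge into deep water \cite{FM}.

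A mathematical theory of wave-structure interactions in shallow water was initiated by Lannes \cite{Lannes}, who treats the hull as a constraint on the water depth. Godlewski, Parisot, Sainte-Marie and Wahl \cite{GPSW1,GPSW2} use a unilateral form of this constraint in their simulations. For vertical sidewalls, local well-posedness in dimension $d=2$ is proved in \cite{Bocchi} under radial symmetry and in \cite{IL2} for a general fixed obstacle. For moving contact lines, Iguchi and Lannes proved local well-posedness when $d=1$ \cite{IL1}. When $d=2$ they obtained a priori estimates for irrotational flows around a fixed body \cite{IL3}; this work is our starting point. In \cite{IL1,IL3} the contact line is present from the beginning, the surface meets the hull continuously and transversally, and the flow is subcritical relative to the line. None of these conditions holds in an impact.

The same question arises for the Euler equations with a maximal density constraint \cite{BBCR,DHN}: how does a smooth flow continue once the density has reached its maximum? In one dimension, weak solutions of the pressureless model were constructed by Berthelin \cite{Berthelin}, and singular pressure approximations were studied in \cite{BP,ABP}. We are not aware of an existence theorem in two dimensions, without symmetry, for the formation of a congested region or for the motion of a discontinuous front bounding it.

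This paper solves these two problems and shows that Wagner's theory is the limit of the nonlinear one. The contact lines we construct are shocks. They are not covered by Majda's theory \cite{Majda}, since the equations behind them are those of an incompressible fluid.

\subsection{Problem setting}
We include a nonlinearity parameter $\eps\in[0,1]$. The dimensional equations correspond to $\eps=1$, and the limit $\eps\to0$ will be Wagner's. Let $\zeta$ be the surface elevation, $h=H_0+\eps\zeta$ the depth, $v$ the horizontal velocity, $\gr\geq0$ the gravity, and $p$ the excess of the surface pressure over the atmospheric one, divided by the density.

The position of the body is described by coordinates $q$ in an open set $\mathcal O\subset\R^n$. Its bottom is the graph of a smooth function $\zw(t,q,\cdot)$ over the closure of a bounded open set $\mathcal U\subset\R^2$, and we put $H=H_0+\eps\zw$. A free rigid body has $n=6$, while a fixed body or a prescribed motion has $n=0$. Below, $\zw$ is evaluated at $q=q(t)$, and $\dt\zw$ includes the term $q'\cdot\nabla_q\zw$. The model of \cite{Lannes,GPSW1,GPSW2} is, in conservative form,
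\begin{equation}\label{model}
\begin{cases}
\dt\zeta+\nabla\cdot(hv)=0,\\
\dt(hv)+\eps\nabla\cdot(hv\otimes v)+\gr\nabla(H_0\zeta+\frac\eps2\zeta^2)+H\nabla p=0,\\
\zeta\leq\zw,\qquad p\geq0,\qquad p\,(\zw-\zeta)=0,
\end{cases}
\end{equation}
with $p=0$ and no constraint outside $\mathcal U$.

Let $\cI(t)$ be the wetted region, $\Gamma(t)$ its boundary, $N$ the outward unit normal, $\sigma$ the normal speed, and $\Sigma$ the surface swept by $\Gamma(t)$ in space-time. In $\cI(t)$ we write $u$ for the velocity and put $P=\gr\zw+p$, so that
\begin{equation}\label{int}
\dt\zw+\nabla\cdot(Hu)=0,\qquad \dt u+\eps(u\cdot\nabla)u+\nabla P=0\qquad\text{in }\cI(t).
\end{equation}
The body obeys Lagrange's equations
\begin{equation}\label{body}
q''=F_{\rm b}(t,q,q')+M(q)^{-1}\int_{\cI(t)}p\,\nabla_q\zw\,{\rm d}x,
\end{equation}
where $F_{\rm b}$ is smooth and $M$ is smooth, symmetric and positive definite.

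From now on $\zeta,h,v$ refer to the exterior flow. We introduce the gap and the speeds of the contact line relative to the fluid,
\[
\delta=\zw-\zeta,\qquad w=\sigma-\eps v\cdot N,\qquad \wi=\sigma-\eps u\cdot N.
\]
For $w\neq0$, the Rankine--Hugoniot conditions of \eqref{model} are
\begin{equation}\label{RH}
u=v+jN,\qquad j=\frac{\delta w}{H},\qquad P=\gr\zeta+\frac{\eps\gr\delta^2}{2H}+\frac hH\,jw\qquad\text{on }\Gamma(t),
\end{equation}
and they imply $\wi=hw/H$. If $\delta=0$, these are the matching conditions of \cite{IL3}. If $\delta>0$, the contact line is a bore attached to the hull. We show in Section \ref{sect:jump} that a physically admissible bore outruns the waves, so that the exterior flow does not feel the body. We therefore regard $(\zeta,v)$ as a \emph{given} smooth solution of the shallow water equations without body on $[0,t_0]\times\R^2$, with $h>0$.

A \emph{smooth solution} of \eqref{int}--\eqref{RH} consists of a smooth family of smooth open sets $\cI(t)\Subset\mathcal U$, a smooth trajectory $q$, and functions $u,p$ smooth up to $\Sigma$. We require $H>0$ on $\overline{\cI(t)}$, and $\delta>0$, $w>0$ on $\Gamma(t)$. The solution is \emph{admissible} if $p\geq0$ in $\cI(t)$ and $\delta>0$ in $\mathcal U\setminus\cI(t)$. Together with the exterior flow, it is then a weak solution of \eqref{model} which dissipates energy.

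\subsection{Main results}
We assume that the first contact occurs at $(t,x)=(0,0)$, where $0\in\mathcal U$, and that it is nondegenerate.

\begin{assumption}\label{ass}
For the initial data $q(0)=q_0$, $q'(0)=q_1$, the following hold.
\begin{enumerate}
\item[{\rm(i)}] $\delta(0,0)=0$, and $\delta(0,x)>0$ for $x\in\overline{\mathcal U}\setminus\{0\}$.
\item[{\rm(ii)}] The matrix $Q=\frac12\nabla^2\delta(0,0)$ is positive definite.
\item[{\rm(iii)}] The closing speed $V=-\dt\delta(0,0)$ is positive.
\end{enumerate}
\end{assumption}

An \emph{impact solution} on $[0,t_1]$ is a smooth solution on $(0,t_1]$ such that $\cI(t)=\{T<t\}$, where the wetting time $T(x)$ is smooth, vanishes at the origin and is positive elsewhere. We require that $u,p$ be smooth on the closed set $\{T(x)\leq t\leq t_1\}$, and that $q$ be smooth on $[0,t_1]$ with the given initial data.

\begin{theorem}\label{th1}
Under Assumption \ref{ass}, there exist $t_1>0$ and a unique impact solution on $[0,t_1]$, and it is admissible. Let $H_*=h(0,0)$ and let $K$ be the unique positive definite symmetric matrix such that
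\begin{equation}\label{K}
K+\frac{2K^2}{\tr K}=Q.
\end{equation}
Then $T(x)=V^{-1}x\cdot Kx+O(|x|^3)$, and
\[
p(0,0)=\frac{V^2}{2H_*\tr K},\qquad
\int_{\cI(t)}p\,{\rm d}x=\frac{\pi V^3\,t}{2H_*\tr K\sqrt{\det K}}+O(t^2).
\]
\end{theorem}

The second theorem concerns the subsequent motion, with no smallness assumption. Consider smooth data $(\cI(0),u(0),q(0),q'(0))$ with $H>0$ on $\overline{\cI(0)}\subset\mathcal U$, and with $\delta>0$ and $(u-v)\cdot N>0$ on $\Gamma(0)$. We call them \emph{compatible} if they are the initial values of a smooth quadruple $(\cI,u,p,q)$ which satisfies \eqref{int}--\eqref{RH} up to errors vanishing to infinite order at $t=0$. This is the usual necessary condition for a smooth solution of a mixed problem to exist.

\begin{theorem}\label{th2}
For all compatible data, \eqref{int}--\eqref{RH} has a unique smooth solution on some interval $[0,t_1]$. A smooth solution on $[0,t^*)$, $t^*<t_0$, extends beyond $t^*$ provided that:
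\begin{enumerate}
\item[{\rm(i)}] $\Sigma$ and $q$ extend up to $t=t^*$ with regularity $C^{12}$ and finite speed $\sigma$;
\item[{\rm(ii)}] $\Gamma(t^*)$ is embedded, $\overline{\cI(t^*)}\subset\mathcal U$, and $q(t^*)\in\mathcal O$;
\item[{\rm(iii)}] $H>0$ on $\overline{\cI(t^*)}$, and $\delta>0$, $w>0$ on $\Gamma(t^*)$.
\end{enumerate}
\end{theorem}

Finally, consider a hull $z=\eps H_0f(x/L)-V_0t$ entering calm water. Measure $x$ in units of $L$, depths in units of $H_0$, and $t$ in units of $\eps H_0/V_0$. We obtain the above equations with $\gr$ replaced by $\eps^2\gr H_0^3/(V_0L)^2$, which we keep fixed and call $\gr$ again, and with
\begin{equation}\label{calm}
H_0=1,\qquad \zeta=0,\qquad v=0,\qquad \zw=f(x)-t.
\end{equation}
Wagner's approximation of the wetted region is $\cI^0(t)=\{\cW(t,\cdot)>0\}$, where $\cW(t,\cdot)$ is the compactly supported solution of the obstacle problem
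\begin{equation}\label{obst}
\cW\geq0,\qquad \Delta\cW\leq f-t,\qquad \cW\,(\Delta\cW-f+t)=0\qquad\text{in }\R^2.
\end{equation}

\begin{theorem}\label{th3}
Let $f\in C^\infty(\R^2)$ be convex, with $f(0)=0$, $\nabla f(0)=0$ and $\nabla^2f(0)>0$. Let $t_1>0$ be arbitrary and let $\mathcal U$ be a sufficiently large disc. Then $\cI^0$, $u^0=-\nabla\dt\cW$ and $P^0=\dt^2\cW$ form an impact solution on $[0,t_1]$ for \eqref{calm} with $\eps=0$. For all small $\eps>0$, the impact solution for \eqref{calm} exists on $[0,t_1]$ and satisfies
\[
|T^\eps(x)-T^0(x)|\leq C\eps|x|^2,\qquad |u^\eps-u^0|+|p^\eps-p^0|\leq C\eps,
\]
where $T^0,u^0,p^0$ are extended smoothly. If the normal speed of $\partial\cI^0(t)$ exceeds $\sqrt\gr$ for $0<t\leq t_1$, the solution is admissible for small $\eps$.
\end{theorem}

\begin{remark}
{\bf i.} Theorem \ref{th1} covers a falling body as well as a wave rising against a fixed obstacle. For a sphere of radius $R$ on calm water, the wetted radius is $2\sqrt{RVt}$ to leading order and $p(0,0)=V^2R/H_*$. Such leading terms belong to the formal theory; the new point is that an exact solution exists and has them. For constant $\zw$, the theorem describes the onset of congestion in the two-dimensional Euler equations with a maximal density, with quadratic pressure $(\gr>0)$ or without pressure $(\gr=0)$.

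{\bf ii.} The existence and uniqueness proofs use \eqref{RH} only through the inequality $\wi>0$ and the form $j=\mathsf a\delta w$, $P=\gr\zeta+\mathsf c\delta^2+\mathsf bjw$. Here $\mathsf a>0$, $\mathsf b>0$ and $\mathsf c$ are smooth functions of $(\eps,h,H)$, with $\mathsf aH=\mathsf b=1$ when $h=H$. They therefore also apply, while $H<4h$, to the conditions at the root of a spray jet used in \cite{Korobkin1,HOO}, for which $\gr=\mathsf c=0$, $\mathsf a=2/(H+\sqrt{hH})$ and $\mathsf b=\sqrt{h/H}$.

{\bf iii.} The solutions are physical until $p$ vanishes, typically on $\Gamma(t)$, where the bore is then expected to leave the hull. Since $t_1$ is arbitrary, Theorem \ref{th3} reaches this moment whenever Wagner's contact line slows below $\sqrt\gr$. We do not treat the detachment or the subcritical regime of \cite{IL3}. Uniqueness is proved in the classes defined above, not among all weak solutions.
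\end{remark}

\subsection{Organization of this article}
In Section \ref{sect:BP} we replace the first equation of \eqref{int} by a Poisson equation for $P$ and by its own trace on $\Sigma$. This device is familiar in computational fluid dynamics \cite{HKR}. Here the trace turns out to be a wave equation for the contact line, damped by the Dirichlet-to-Neumann map. Section \ref{sect:EE} shows that the damping supplies exactly the regularity of $\nabla P$ that the velocity requires, so that no derivative is lost.

In Section \ref{sect:NL} we correct approximate solutions into exact ones by a remainder which is flat at the initial time, a strategy used for fronts and singular initial configurations in \cite{Majda,Alinhac}. This proves Theorem \ref{th2}. In Section \ref{sect:imp} we construct an approximate solution at the impact point and prove Theorem \ref{th1}. Theorem \ref{th3} is proved in Section \ref{sect:W}.

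\section{Basic properties of the model}\label{sect:BP}
We first identify the admissible discontinuous contact lines. We then derive an equivalent formulation and write it on a fixed domain, in variables which also resolve the impact point.

\subsection{Jump conditions and dissipation of energy}\label{sect:jump}
The jump conditions of \eqref{model} are
\begin{equation}\label{RH0}
\sigma\delta=(Hu-hv)\cdot N,\qquad hw\,(u-v)=\bigl(Hp+\tfrac12\gr\delta(H+h)\bigr)N.
\end{equation}
Since $H-h=\eps\delta$, they are equivalent to \eqref{RH} when $w\neq0$. The energy density is $\frac12(h|v|^2+\gr\zeta^2)$ and its flux is $hv(\frac\eps2|v|^2+\gr\zeta+p)$. Substituting \eqref{RH0} in their jumps, we find that the pressure on $\Gamma(t)$ and the energy $\mathfrak D$ lost per unit length and time are
\[
p=\frac{h\delta}{H^2}(w^2-w_*^2),\qquad \mathfrak D=\frac{h\delta^2w}{2H^2}(w^2-\gr H),\qquad w_*^2=\frac{\gr H(H+h)}{2h}.
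\]
Let $\eps,\gr,\delta>0$. Then $w_*^2>\gr H>\gr h$, so that $p\geq0$ and $\mathfrak D\geq0$ hold together if and only if $w\geq w_*$. In that case all characteristics of the exterior system leave the exterior region through $\Gamma(t)$. By local uniqueness for symmetric hyperbolic systems, the exterior flow is the one that would exist without the body.

\subsection{An equivalent formulation}
Put
\[
D_t=\dt+\eps u\cdot\nabla,\qquad \fa=H^{-1}D_t\zw,\qquad \Theta=\nabla\cdot u+\fa.
\]
The first equation of \eqref{int} reads $\Theta=0$. The vector fields $\cD=D_t+\wi\partial_N$ and $\dtan=N^\perp\cdot\nabla$ are tangent to $\Sigma$, and $\varkappa=N^\perp\cdot\dtan N$ is the curvature of $\Gamma(t)$.

\begin{proposition}\label{prop:equiv}
Let $\cI,u,P,q$ be smooth and satisfy \eqref{body}, \eqref{RH} with $w>0$, and the second equation of \eqref{int}. Then $\Theta=0$ on $\Sigma$ if and only if
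\begin{equation}\label{front}
\cD j+\wi j\varkappa+\partial_NP=-N\cdot\cD v-\wi(N^\perp\cdot\dtan v+\fa)\qquad\text{on }\Sigma,
\end{equation}
and $D_t\Theta=0$ in $\cI(t)$ if and only if
\begin{equation}\label{poisson}
-\nabla\cdot(H\nabla P)+\nabla_q\zw\cdot M^{-1}\!\int_{\cI(t)}P\,\nabla_q\zw\,{\rm d}x=\eps H\tr\bigl((\nabla u)^2\bigr)+R_0.
\end{equation}
Here $R_0$ is a fixed smooth function of $t,x,q,q',u$ and $\int_{\cI(t)}\zw\nabla_q\zw\,{\rm d}x$.
\end{proposition}

\begin{proof}
On $\Sigma$, the normal component of $D_tu+\nabla P=0$ is
\[
N\cdot\cD u-\wi N\cdot\partial_Nu+\partial_NP=0,
\]
and $N\cdot\partial_Nu=\Theta-\fa-N^\perp\cdot\dtan u$. Inserting $u=v+jN$ in the tangential derivatives, we see that the two sides of \eqref{front} differ by $\wi\Theta$.

In $\cI(t)$ we have $D_t\nabla\cdot u=-\Delta P-\eps\tr((\nabla u)^2)$. Moreover, $HD_t\fa$ is the sum of $q''\cdot\nabla_q\zw-\nabla H\cdot\nabla P$ and a smooth function of $(t,x,q,q',u)$. We eliminate $q''$ by \eqref{body} and collect the remaining terms in $R_0$. The two sides of \eqref{poisson} then differ by $HD_t\Theta$.
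\end{proof}

\begin{remark}
With frozen coefficients, a perturbation $e^{zt+i\xi s}$ of a straight contact line satisfies \eqref{RH}, \eqref{front} and \eqref{poisson} at principal order when $z^2+2\wi|\xi|z+w\wi\xi^2=0$. The roots have real part $-\wi|\xi|$, so that an advancing bore damps its own corrugations.
\end{remark}

\subsection{Fixing the boundary}\label{sect:fix}
We treat together a regular case and an impact case:
\begin{align*}
{\rm(R)}\quad&\tau=t\in I=[0,\tau_0],&&\ell=1,&&\beta=0,&&v_0=0;\\
{\rm(I)}\quad&\tau=\log t\in I=(-\infty,\tau_0],&&\ell=\sqrt t,&&\beta=\tfrac12,&&v_0=v(0,0).
\end{align*}
In both, ${\rm d}t=\ell^2{\rm d}\tau$ and $\dta\ell=\beta\ell$. A function is called \emph{flat} if, in case (R), it vanishes to infinite order at $\tau=0$, or if, in case (I), all its derivatives are $O(e^{\mu\tau})$ for every $\mu$.

Let $D$ be a smooth bounded open set with outward normal $\nu$, and let $s$ be the arc length on $\partial D$, oriented by $\partial_sy=\nu^\perp$. Functions on $\partial D$ are extended to a collar as constants along the normals, and $\chi$ is a cut-off function of the distance to $\partial D$, supported in this collar and equal to $1$ near $\partial D$. We parametrize $\cI(t)$ by
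\[
x=\ell\varphi(\tau,y),\qquad \varphi(\tau,y)=\varphi_0(\tau,y+\chi\gamma\nu),\qquad y\in D,
\]
where the unknown $\gamma(\tau,s)$ is small in $L^\infty$. The given map $\varphi_0$ is the identity except in Section \ref{sect:W}. There it is a family of orientation preserving diffeomorphisms which is smooth in $\ell$ up to $\ell=0$. We put $J=\det\partial\varphi$ and $\nabla^\varphi=(\partial\varphi)^{-\rm T}\nabla$, and we rescale by
\[
u=v_0+\ell\tilde u,\quad q=q_0+\ell^2\tilde q,\quad \delta=\ell^2\tilde\delta,\quad j=\ell\tilde\jmath,\quad (w,\wi)=\ell^{-1}(\tilde w,\tilde w_{\rm i}).
\]
In case (I), $\delta$ and $\nabla\delta$ vanish at the impact point. Hence $\tilde\delta$ and $(v-v_0)/\ell$ are smooth functions of $(\ell,\varphi,\tilde q)$ up to $\ell=0$.

The unknowns will be $P$ and $W=(Z,Y,\tilde u)$, where
\[
Z=(\psi,k,\gamma),\qquad \psi=P_{|\partial D},\qquad k=\partial_s\gamma,\qquad Y=(\tilde q,q').
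\]
A \emph{coefficient} is a smooth function of $(\tau,y,W)$, and possibly of finitely many integrals over $D$ of such functions, whose derivatives are bounded uniformly in $\tau$ and locally uniformly in $W$. It involves no derivative of $W$. For instance, $\partial\varphi$ and $N$ are coefficients.

The conditions \eqref{RH} become
\[
\tilde w=H\Bigl(\frac{\psi-\gr\zeta-\eps\gr\delta^2/(2H)}{h\tilde\delta}\Bigr)^{1/2},\qquad \tilde\jmath=\frac{\tilde\delta\tilde w}{H},\qquad \tilde u=U:=\frac{v-v_0}{\ell}+\tilde\jmath N.
\]
Thus $\tilde w$ and $\tilde\jmath$ are coefficients which do not depend on $k$ and have positive derivatives with respect to $\psi$.

The normal speed satisfies $N\cdot(\beta\varphi+\dta\varphi)=\ell\sigma=\tilde w+\eps\ell v\cdot N$. Since $N\cdot(\partial\varphi_0)\nu>0$, we can solve for $\dta\gamma$ and then differentiate in $s$:
\begin{equation}\label{kin}
\dta\gamma=G,\qquad \dta k-G_\psi\partial_s\psi-G_k\partial_sk=G_\gamma k+G_s.
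\end{equation}
Here $G$ is a coefficient and $G_\psi>0$.

Next, let $A=HJ(\partial\varphi)^{-1}(\partial\varphi)^{-\rm T}$ and let $\theta$ be the polar angle of $N$. On $\partial D$ we have
\[
\ell\partial_NP=\frac{\nu\cdot A\nabla P}{H|\partial_s\varphi|},\qquad \ell\varkappa=\frac{\partial_s\theta}{|\partial_s\varphi|},\qquad \ell^2\cD=\dta+b_0\partial_s,
\]
with a coefficient $b_0$. Increasing $k$ turns the tangent towards the outward normal, so that $\theta_k<0$. We multiply \eqref{front} by $\ell H|\partial_s\varphi|$ and use $\dta\gamma=G$, $\partial_s\gamma=k$ and $\dta\tilde q=q'-2\beta\tilde q$. All negative powers of $\ell$ cancel, and we obtain
\[
S_1\dta\psi+B_{11}\partial_s\psi+B_{12}\partial_sk+\nu\cdot A\nabla P=F_1,
\]
with coefficients $B_{11}$, $F_1$, $S_1=H|\partial_s\varphi|\tilde\jmath_\psi>0$ and $B_{12}=H\tilde w_{\rm i}\tilde\jmath\,\theta_k<0$. Multiplying the equation for $k$ by $-B_{12}/G_\psi>0$ makes the system for $Z$ symmetric.

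We finally multiply \eqref{poisson} by $\ell^2J$ and transform the momentum equation and \eqref{body}. This gives
\begin{equation}\label{sys}
\begin{cases}
S\dta Z+B\partial_sZ+(\nu\cdot A\nabla P)\mathbf e_1=F&\text{on }\partial D,\\
-\nabla\cdot(A\nabla P)+b\cdot\int_DbP=\mathcal Q(\nabla\tilde u,\nabla\tilde u)+R&\text{in }D,\\
\dta Y=L_0+L_1\int_DbP,\\
\dta\tilde u+\mathbf c\cdot\nabla\tilde u+\beta\tilde u+\nabla^\varphi P=0&\text{in }D,\\
P=\psi,\qquad\tilde u=U&\text{on }\partial D,
\end{cases}
\end{equation}
where $b=\ell^2JM^{-1/2}\nabla_q\zw$ and $\mathbf c=(\partial\varphi)^{-1}(\eps\ell u-\beta\varphi-\dta\varphi)$. All of $S,B,A,F,b,R,L_0,L_1,\mathbf c,U$ and the bilinear form $\mathcal Q$ are coefficients, and $U$ does not depend on $\tilde u$. The properties we use are
\begin{equation}\label{struct}
S=S^{\rm T}>0,\qquad B=B^{\rm T},\qquad A=A^{\rm T}>0,\qquad \mathbf c\cdot\nu<0\ \text{ on }\partial D.
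\end{equation}
The last one holds because $\mathbf c\cdot\nu=-\tilde w_{\rm i}|(\partial\varphi)^{-\rm T}\nu|$.

An \emph{approximate solution} is a pair $(W^\ap,P^\ap)$, bounded on $I$ with all its derivatives, such that:
\begin{itemize}
\item $\gamma^\ap$ is small and $k^\ap=\partial_s\gamma^\ap$;
\item $H$ in $D$, and $\tilde\delta,\tilde w$ on $\partial D$, have positive lower bounds;
\item the last line of \eqref{sys} holds exactly;
\item the residuals of the other lines, and $\Theta$, are flat.
\end{itemize}
The coefficients are then defined, and \eqref{struct} holds uniformly, in a fixed $L^\infty$ neighborhood of $W^\ap$.

Suppose that smooth functions satisfy \eqref{int}--\eqref{RH} up to flat errors and obey the above bounds. The proof of Proposition \ref{prop:equiv} and the computations of this subsection show that they satisfy \eqref{sys} up to flat errors. Adding a flat function to $\tilde u$ makes the last line exact and produces an approximate solution.

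\section{Energy estimate of a linearized problem}\label{sect:EE}
We fix an approximate solution and estimate one step of an iterative scheme for \eqref{sys}. In this section and in Section \ref{sect:corr} we write $u$ for $\tilde u$. We put
\[
\|f(\tau)\|_m^2=\sum_{i\leq m}\|\dta^if(\tau)\|_{H^{m-i}(D)}^2,
\]
and write $|f|_m$ for the analogous norm of a function of $(\tau,s)$ or of $\tau$ alone. The norm of the dual of $H^1(D)$ is $\|\cdot\|_*$. The sum of the norms of order $m$ of the residuals is $r_m(\tau)$.

\subsection{Derivation of a linearized problem}
Let $\hat W-W^\ap$ be flat and small in $L^\infty$, with $\hat u=U(\hat W)$ on $\partial D$. We define $(W,P)$ by solving \eqref{sys} with all coefficients except $U$ evaluated at $\hat W$, and with $\mathcal Q$ applied to $\nabla\hat u$. One solves first for $(Z,P)$, then for $Y$, and last for $u$. Hats denote evaluation at $\hat W$, and dots denote differences from the approximate solution. We obtain
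\begin{equation}\label{lin1}
\begin{cases}
\hat S\dta\dot Z+\hat B\partial_s\dot Z+\nu\cdot(\hat A\nabla\dot P+f_0)\,\mathbf e_1=f_1,\qquad \dot P=\dot\psi&\text{on }\partial D,\\
-\nabla\cdot(\hat A\nabla\dot P+f_0)+\hat b\cdot\int_D\hat b\dot P=f_2&\text{in }D,
\end{cases}
\end{equation}
and
\begin{equation}\label{lin2}
\begin{cases}
\dta\dot Y=\hat L_1\int_D\hat b\dot P+f_3,\\
\dta\dot u+\hat{\mathbf c}\cdot\nabla\dot u+\beta\dot u+\nabla^{\hat\varphi}\dot P=f_4,\qquad \dot u_{|\partial D}=U(W)-U(W^\ap).
\end{cases}
\end{equation}
Here $f_0=(\hat A-A^\ap)\nabla P^\ap$. Each other $f_i$ is a residual plus terms in which a difference $a(\hat W)-a(W^\ap)$ of coefficients is paired with the approximate solution or its derivatives. In addition, $f_2$ contains $\hat{\mathcal Q}(\nabla\hat u,\nabla\hat u)-\mathcal Q^\ap(\nabla u^\ap,\nabla u^\ap)$.

\subsection{Basic estimate}
\begin{lemma}\label{lem:basic}
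Smooth solutions of \eqref{lin1} satisfy
\[
\frac{\rm d}{{\rm d}\tau}\int_{\partial D}\hat S\dot Z\cdot\dot Z+c\|\dot P\|_{H^1}^2\leq C\bigl(|\dot Z|_0^2+\|f_0\|_0^2+|f_1|_0^2+\|f_2\|_*^2\bigr).
\]
The constants depend only on $D$, on lower bounds for $\hat S,\hat A$, and on the $C^1$ norms of $\hat S,\hat B$.
\end{lemma}

\begin{proof}
Multiply the first equation by $\dot Z$ and integrate over $\partial D$. By Green's formula and the second equation,
\[
\int_{\partial D}\dot\psi\,\nu\cdot(\hat A\nabla\dot P+f_0)=\int_D(\hat A\nabla\dot P+f_0)\cdot\nabla\dot P+\Bigl|\int_D\hat b\dot P\Bigr|^2-\int_Df_2\dot P.
\]
We conclude with the symmetry of $\hat S$ and $\hat B$, Young's inequality, and $\|\dot P\|_{H^1}\leq C(\|\nabla\dot P\|_0+|\dot\psi|_0)$.
\end{proof}

To bound the quadratic term in $f_2$ we use the following consequence of an integration by parts:
\begin{equation}\label{dual}
\|a\,\nabla f\|_*\leq C\|a\|_{W^{1,\infty}}\bigl(\|f\|_0+|f|_0\bigr).
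\end{equation}

\subsection{Higher order estimates}
Let $\varrho$ be a smooth function equal to the signed distance near $\partial D$, with $\nabla\varrho=\nu$ there. The field $\mathcal X=\nabla^\perp\varrho\cdot\nabla$ is divergence free and equals $\partial_s$ on $\partial D$. For $\alpha\in\mathbb N^2$ let $\fd^\alpha=\dta^{\alpha_0}\mathcal X^{\alpha_1}$, and put
\begin{gather*}
E_m=|\dot Z|_m^2+|\dot Y|_m^2+\|\dot u\|_m^2,\qquad \Pi_m=\sum_{i\leq m}\|\dta^i\dot P\|_{H^{m+1-i}},\\
\mathcal F_m=\sum_{|\alpha|\leq m}\int_{\partial D}\hat S\fd^\alpha\dot Z\cdot\fd^\alpha\dot Z+|\dot Y|_m^2.
\end{gather*}
The quantity $\mathcal F_m$ is equivalent to $|\dot Z|_m^2+|\dot Y|_m^2$. We write $\hat E_m$ for the quantity $E_m$ associated with $\hat W$.

\begin{proposition}\label{prop:EE}
Let $m\geq8$. With constants depending only on the approximate solution, $m$ and $\sup\hat E_{m-1}$, we have
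\begin{equation}\label{EE1}
\frac{\rm d}{{\rm d}\tau}\mathcal F_m+c\,\Pi_m^2\leq C\bigl(\mathcal F_m+(1+\mathcal F_{m-1})\hat E_m+r_m^2\bigr).
\end{equation}
If $(\dot Z,\dot Y)$ is small in $L^\infty$, then with a constant depending also on $\sup\mathcal F_{m-1}$,
\begin{equation}\label{EE2}
\frac{\rm d}{{\rm d}\tau}\|\dot u\|_m^2\leq C\bigl(\Pi_m^2+E_m+(1+E_{m-1})\hat E_m+r_m^2\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Put $\fr=(1+\mathcal F_{m-1}^{1/2})\hat E_m^{1/2}+r_m$.

\noindent{\bf Step 1.} Products and source terms.
In a product of derivatives whose orders add up to at most $m+2$, at most one factor has order greater than $m-3$. Derivatives of order at most $m-3$ are bounded pointwise by the norm of order $m-1$. For any coefficient $a$ and any space-time derivative $\partial^\alpha$ with $|\alpha|\leq m$, it follows that
\begin{equation}\label{prod}
\|\hat a-a^\ap\|_m\leq C\hat E_m^{1/2},\qquad \|[\partial^\alpha,\hat a]f\|_0\leq C\bigl(\|f\|_{m-1}+\hat E_m^{1/2}\|f\|_{m-2}\bigr),
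\end{equation}
and likewise on $\partial D$. We claim that
\begin{equation}\label{sources}
\|(f_0,f_4)\|_m+|(f_1,f_3)|_m+\|f_2\|_{m-1}+\sum_{|\alpha|\leq m}\|\fd^\alpha f_2\|_*\leq C(\hat E_m^{1/2}+r_m).
\end{equation}
The only term not covered by the preceding remarks occurs in $\fd^\alpha f_2$ with $|\alpha|=m$. It is the product of a Lipschitz function and $\nabla\fd^\alpha(\hat u-u^\ap)$. We bound it by \eqref{dual}, since $\fd^\alpha(\hat u-u^\ap)=\fd^\alpha(\hat U-U^\ap)$ on $\partial D$.

\noindent{\bf Step 2.} Elliptic estimates.
The nonlocal term in \eqref{lin1} is nonnegative, so the Dirichlet problem for $\dot P$ is coercive. We apply elliptic regularity successively to $\dot P,\dta\dot P,\dots$, and bound the commutators by \eqref{prod}. This yields first $\Pi_{m-2}\leq C(1+|\dot Z|_{m-1})$, so that $\hat E_m^{1/2}\Pi_{m-2}\leq C\fr$, and then
\begin{equation}\label{ell}
\Pi_{m-1}\leq C(|\dot Z|_m+\fr),\qquad \Pi_m\leq C\Bigl(\sum_{|\alpha|\leq m}\|\fd^\alpha\dot P\|_{H^1}+|\dot Z|_m+\fr\Bigr).
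\end{equation}
In the second inequality we used that the sum controls $|\dta^i\dot\psi|_{H^{m-i+1/2}}$ for $i\leq m$, by the trace theorem.

\noindent{\bf Step 3.} The contact line and the body.
Since $\mathcal X$ is divergence free and $\mathcal X\varrho=0$, every vector field $\mathbf f$ satisfies
\[
\mathcal X(\nabla\cdot\mathbf f)=\nabla\cdot[\mathcal X,\mathbf f]\ \text{ in }D,\qquad \partial_s(\nu\cdot\mathbf f)=\nu\cdot[\mathcal X,\mathbf f]\ \text{ on }\partial D.
\]
Hence $\fd^\alpha(\dot Z,\dot P)$ solves a system of the form \eqref{lin1}, in which $f_0$ is replaced by
\[
\dta^{\alpha_0}[\mathcal X,\cdot\,]^{\alpha_1}(\hat A\nabla\dot P+f_0)-\hat A\nabla\fd^\alpha\dot P.
\]
If $\alpha_1=0$, we keep the term $\hat b\cdot\int_D\hat b\,\fd^\alpha\dot P$ on the left. If $\alpha_1\geq1$, the differentiated nonlocal term contains at most $m-1$ derivatives of $\dot P$, and we move it to the right.

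By \eqref{prod} and \eqref{sources}, the new source terms are bounded by $C(|\dot Z|_m+\Pi_{m-1}+\fr)$ in the norms of Lemma \ref{lem:basic}. We apply that lemma, sum over $|\alpha|\leq m$, and use \eqref{ell}. The equation for $\dot Y$ gives $|\dta\dot Y|_m\leq C(\Pi_m+\fr)$, and Young's inequality completes the proof of \eqref{EE1}.

\noindent{\bf Step 4.} The velocity.
Put $f=f_4-\nabla^{\hat\varphi}\dot P-\beta\dot u$, so that $\|f\|_m\leq C(\Pi_m+\|\dot u\|_m+\fr)$. We apply $\partial^\alpha$, $|\alpha|\leq m$, to the transport equation and multiply by $\partial^\alpha\dot u$. By \eqref{prod}, we get \eqref{EE2} up to the boundary terms $|\partial^\alpha\dot u|_0^2$.

Near $\partial D$ the equation can be solved for $\partial_\nu\dot u$, because $\hat{\mathbf c}\cdot\nu<0$. An induction on the number of normal derivatives, with the trace theorem for derivatives of order at most $m-1$, gives
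\[
\sum_{|\alpha|\leq m}|\partial^\alpha\dot u|_0\leq C\bigl(|U(W)-U(W^\ap)|_m+\|f\|_m+\|\dot u\|_m+\hat E_m^{1/2}\|\dot u\|_{m-1}\bigr).
\]
The first term on the right is at most $C\mathcal F_m^{1/2}$.
\end{proof}

\subsection{Solvability}
The problems \eqref{lin1} and \eqref{lin2} have unique flat solutions. Suppose first that the data vanish near the left end of $I$. Solving the Dirichlet problem expresses $\nu\cdot(\hat A\nabla\dot P+f_0)$ as $\Lambda(\tau)\dot\psi$ plus a known smooth function. The Dirichlet-to-Neumann map $\Lambda(\tau)$ is a nonnegative classical pseudodifferential operator of order one, smooth in $\tau$. The resulting system for $\dot Z$ and its backward adjoint satisfy energy estimates in every Sobolev space, so it has a smooth solution by the duality argument of \cite[Section 23.1]{Hormander}. Then $\dot Y$ is found by integration and $\dot u$ by characteristics.

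For flat data we cut off near the left end of $I$ and remove the cut-off. The proof of Proposition \ref{prop:EE}, with fixed smooth coefficients, bounds the energy of order $m$ by $C\int^\tau e^{C(\tau-\tau')}(\text{data})^2\,{\rm d}\tau'$. This gives the convergence and the flatness of the limit.

\section{Propagation of the contact line}\label{sect:NL}
We now solve the nonlinear problem near an approximate solution, in both cases (R) and (I), and deduce Theorem \ref{th2}.

\subsection{Correction of approximate solutions}\label{sect:corr}
Put $[E]_\mu=\sup_Ie^{\mu(\tau_0-\tau)}E(\tau)$.

\begin{proposition}\label{prop:NL}
There exist $\eta>0$ and numbers $\mu_m$, $m\geq8$, depending only on the bounds for the approximate solution and the coefficients, with the following property. If $[r_8^2]_{\mu_8}\leq\eta$, then \eqref{sys} has a solution on $I$ such that $(\dot W,\dot P)$ is flat and
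\begin{equation}\label{bound}
[E_m]_\mu\leq[r_m^2]_\mu\qquad(m\geq8,\ \mu\geq\mu_m).
\end{equation}
It defines a smooth solution of \eqref{int}--\eqref{RH}. Two solutions of \eqref{sys} near $W^\ap$, bounded with their derivatives, coincide if their difference is flat in case {\rm(I)}, or vanishes at $\tau=0$ in case {\rm(R)}.
\end{proposition}

Since the residuals are flat, the hypothesis always holds after decreasing $\tau_0$.

\begin{proof}
Starting from $W^{(0)}=W^\ap$, let $W^{(i+1)}$ be obtained from $\hat W=W^{(i)}$ as in Section \ref{sect:EE}.

\noindent{\bf Step 1.} Uniform bounds.
Assume that $[\hat E_8]_{\mu_8}\leq[r_8^2]_{\mu_8}\leq\eta\leq1$. Then $\hat E_8\leq1$, so \eqref{EE1} is linear for $m=8$. By Gronwall's inequality, $(\dot Z,\dot Y)$ is small when $\mu_8$ is large and $\eta$ is small. Thus $U(W)$ is defined and \eqref{EE2} applies. Adding a small multiple of \eqref{EE2} to \eqref{EE1} and integrating from the left end of $I$, we obtain
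\[
E_m(\tau)\leq C\int^\tau e^{C(\tau-\tau')}(\hat E_m+r_m^2)(\tau')\,{\rm d}\tau'
\]
for $m=8$. For $\mu\geq3C$ this implies $[E_m]_\mu\leq\frac12([\hat E_m]_\mu+[r_m^2]_\mu)$. Hence all iterates satisfy \eqref{bound} with $m=8$.

Suppose that they all satisfy \eqref{bound} at order $m-1$. Then $E_{m-1}$ and $\hat E_{m-1}$ are bounded uniformly in $i$, and the same inequality holds at order $m$ with a new constant. By induction, \eqref{bound} holds for all $m$ on the same interval.

\noindent{\bf Step 2.} Convergence and uniqueness.
The difference of two consecutive iterates solves \eqref{lin1}--\eqref{lin2} with the earlier one in place of the approximate solution, and without residuals. Let $e_i$ be the squared $L^2$ norm of $W^{(i+1)}-W^{(i)}$. By the uniform bounds and \eqref{dual},
\[
\|(f_0,f_4)\|_0+|(f_1,f_3)|_0+\|f_2\|_*\leq Ce_{i-1}^{1/2}.
\]
Lemma \ref{lem:basic} and the $L^2$ estimates for \eqref{lin2} give $e_i(\tau)\leq C\int^\tau e^{C(\tau-\tau')}e_{i-1}\,{\rm d}\tau'$. Therefore $[e_i]_\mu\leq\frac12[e_{i-1}]_\mu$ for large $\mu$. By interpolation the iterates converge with all their derivatives. The pressures converge too, and $\dot P$ is flat, by \eqref{ell}. The same $L^2$ estimate, applied to two solutions, proves uniqueness.

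\noindent{\bf Step 3.} Return to the original equations.
By \eqref{kin}, the flat function $k-\partial_s\gamma$ satisfies $\dta(k-\partial_s\gamma)=G_\gamma(k-\partial_s\gamma)$, so it vanishes. Thus $N$ and $w$ are the true normal and relative speed of $\Gamma(t)$, and the computations of Section \ref{sect:fix} can be reversed.

By Proposition \ref{prop:equiv}, $\Theta$ vanishes on $\Sigma$ and is constant along fluid trajectories. It is also flat. A backward trajectory either reaches $\Sigma$ or survives to the left end of $I$. In both cases $\Theta=0$ along it.
\end{proof}

\subsection{Proof of Theorem \ref{th2}}
Compatible data provide an approximate solution in case (R), with $D=\cI(0)$. Existence and local uniqueness follow from Proposition \ref{prop:NL}. Local uniqueness can be applied at any time, so it gives uniqueness.

For the continuation we follow the classical argument for plane Euler flows with inflow \cite{Yudovich}. By \eqref{RH}, the traces of $u$ and $P$ on $\Sigma$ are bounded in $C^{11}$ up to $t^*$. The surface $\Sigma$ is noncharacteristic for \eqref{int}. Indeed, the first equation gives $N\cdot\partial_Nu$, and since $\wi>0$ the second gives $N^\perp\cdot\partial_Nu$ and $\partial_NP$. Hence all derivatives of $u$ of order at most $8$ are bounded on $\Sigma$.

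The potential vorticity $\Omega=H^{-1}\nabla^\perp\cdot u$ satisfies $D_t\Omega=0$ and is therefore bounded. As $\nabla\cdot(Hu)$ and $u_{|\Sigma}$ are controlled, the standard div-curl estimates give
\[
\|u\|_{W^{l+1,4}}\leq C(1+\|\Omega\|_{W^{l,4}})\quad(l\leq7),\qquad \|\nabla u\|_{L^\infty}\leq C\log(2+\|\Omega\|_{W^{1,4}}).
\]
Let $y=2+\|\Omega\|^4_{W^{7,4}(\cI(t))}$. We differentiate $D_t\Omega=0$ and use the Gagliardo--Nirenberg inequalities. The boundary terms being bounded, we find $y'\leq Cy\log y$. Thus $u$ is bounded in $W^{8,4}$. Using alternately the Dirichlet problem for \eqref{poisson} and the momentum equation, we bound $\dt^iu$ in $W^{8-i,4}$ for $i\leq7$.

Take for $D$ a smooth domain close to $\cI(t^*)$. Near $t^*$, the corresponding unknown $W$ is bounded in $C^7$. We repeat the proof of Proposition \ref{prop:EE} for \eqref{sys} itself, without subtracting an approximate solution. It gives $\mathcal E_m'\leq C(1+\mathcal E_m)$ for $m\geq8$, where $\mathcal E_m$ is equivalent to the squared norm of order $m$ of $W$, and $C$ depends on a bound of order $m-1$. By induction the solution is smooth up to $t^*$. Its values there are compatible data, and the solution issued from them extends it. The junction is smooth, because \eqref{sys} determines all time derivatives from the data.\hfill$\Box$

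\section{Formation of the contact line}\label{sect:imp}
In this section we work under Assumption \ref{ass}. We show that the equations determine a unique Taylor series at the impact point, and we then apply Proposition \ref{prop:NL} in case (I).

\subsection{The formal solution}
On $\Sigma=\{t=T(x)\}$ we have $N=\nabla T/|\nabla T|$ and $\sigma=1/|\nabla T|$. With $\lambda=j/|\nabla T|$, the conditions \eqref{RH} read
\begin{equation}\label{RHT}
\begin{cases}
u=v+\lambda\nabla T,\\
P=\gr\zeta+\frac{\eps\gr\delta^2}{2H}+\frac hH(1-\eps v\cdot\nabla T)\lambda,\\
H\lambda|\nabla T|^2=\delta\,(1-\eps v\cdot\nabla T)
\end{cases}
\qquad\text{at }t=T(x).
\end{equation}
For an impact solution, the second equation shows that $\lambda(x)$ is smooth at the origin.

\begin{proposition}\label{prop:formal}
The equations \eqref{int}, \eqref{body}, \eqref{RHT} have a unique solution in formal power series $T(x)$, $\lambda(x)$, $u(t,x)$, $P(t,x)$, $q(t)$ such that $T(0)=0$, $\nabla T(0)=0$, $\nabla^2T(0)\geq0$, $q(0)=q_0$ and $q'(0)=q_1$. The quadratic part of $T$ is $V^{-1}x\cdot Kx$, and $p(0,0)=\lambda(0)=V^2/(2H_*\tr K)$.
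\end{proposition}

\begin{proof}
Give $x$ weight $1$ and $t$ weight $2$. Let $T_i,\lambda_i,u_i,P_i$ denote the homogeneous parts of weight $i$, and write $q=\sum q_lt^l$. The unknowns of \emph{level} $i\geq0$ are $(T_{i+2},\lambda_i,u_{i+1},P_i)$, together with $q_l$ if $2l=i+2$. The first line of \eqref{RHT} gives $u_0=v_0$.

\noindent{\bf Step 1.} Level zero.
From \eqref{RHT},
\[
u_1=(x\cdot\nabla)v(0,0)+\lambda_0\nabla T_2,\quad P_0=\gr\zeta(0,0)+\lambda_0,\quad H_*\lambda_0|\nabla T_2|^2=x\cdot Qx-VT_2.
\]
Subtracting the exterior mass equation from the interior one at the origin gives
\begin{equation}\label{lam0}
H_*\lambda_0\Delta T_2=V.
\end{equation}
Write $T_2=V^{-1}x\cdot Kx$ with $K\geq0$. Then $K\neq0$, $\lambda_0=V^2/(2H_*\tr K)$, and the remaining equation is \eqref{K}.

For $\kappa>0$, the equation $X+2X^2=Q/\kappa$ has a unique nonnegative symmetric solution $X(\kappa)$, which is positive definite. Its trace decreases strictly from $\infty$ to $0$ as $\kappa$ increases. Now \eqref{K} means that $K=\kappa X(\kappa)$ and $\tr X(\kappa)=1$. So $K$ exists, is unique and is positive definite.

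\noindent{\bf Step 2.} The body.
For smooth $F$, and smooth $T$ with quadratic part $T_2$,
\[
\int_{\{T<\ell^2\}}F(\ell^2,x)\,{\rm d}x=\ell^2\int_{\{\ell^{-2}T(\ell y)<1\}}F(\ell^2,\ell y)\,{\rm d}y.
\]
The last integral is smooth in $\ell$, and the change $y\to-y$ shows that it is even. It is therefore smooth in $t=\ell^2$. For $F=p\nabla_q\zw$, its coefficient of $\ell^i$ involves only levels at most $i$. Consequently the coefficient of $t^{l-2}$ in \eqref{body} determines $q_l$, $l\geq2$, from lower levels.

\noindent{\bf Step 3.} The linear system of level $i\geq1$.
We take the parts of weights $i$ and $i-1$ of the two equations \eqref{int}, and the parts of degrees $i+1$, $i$, $i+2$ of \eqref{RHT}. With $(\dot T,\dot\lambda,\dot u,\dot P)=(T_{i+2},\lambda_i,u_{i+1},P_i)$ and \eqref{lam0}, they become
\begin{equation}\label{level}
\begin{cases}
\nabla\cdot\dot u=*,\qquad \dt\dot u+\nabla\dot P=*,\\
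\dot u(T_2,x)-\lambda_0\nabla\dot T-\dot\lambda\nabla T_2=*,\qquad \dot P(T_2,x)-\dot\lambda=*,\\
\dot\lambda|\nabla T_2|^2+2\lambda_0\nabla T_2\cdot\nabla\dot T+\lambda_0(\Delta T_2)\dot T=*.
\end{cases}
\end{equation}
By Step 2, the right-hand sides $*$ are determined by lower levels.

Let $d_i$ be the dimension of the space of polynomials in $(t,x)$ of weight $i$, so that $d_{i+1}=d_{i-1}+i+2$. There are $(i+3)+(i+1)+2d_{i+1}+d_i$ scalar unknowns and $d_i+2d_{i-1}+2(i+2)+(i+1)+(i+3)$ scalar equations. These numbers are equal, so it suffices to prove injectivity.

\noindent{\bf Step 4.} Injectivity.
Let all right-hand sides vanish. We introduce the analogue of the displacement potential of Wagner's theory \cite{HOW}:
\[
\phi=\lambda_0\dot T-\int_{T_2(x)}^t\dot P\,{\rm d}t',\qquad \Psi=\int_{T_2(x)}^t\phi\,{\rm d}t'.
\]
The first two lines of \eqref{level} give $\nabla\phi=\dot u$ and $\Delta\phi=0$. Hence
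\[
\Delta\Psi=-\dot u(T_2,x)\cdot\nabla T_2-\lambda_0\nabla\cdot(\dot T\nabla T_2),
\]
which vanishes by the last two lines. For each $t>0$, the harmonic polynomial $\Psi(t,\cdot)$ vanishes on the ellipse $\{T_2=t\}$. By the maximum principle $\Psi=0$, and so $\phi=0$. It follows that $\dot u$, $\dot P$, $\dot T$ and $\dot\lambda$ all vanish.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}
By Borel's lemma there are smooth functions $T^\ap,\lambda^\ap,u^\ap,P^\ap,q^\ap$ with the Taylor series of Proposition \ref{prop:formal}. They satisfy the equations up to errors vanishing to infinite order at the origin.

Take $D=\{T_2<1\}$ in case (I). The implicit function theorem, applied to $\ell^{-2}T^\ap(\ell\varphi)=1$ on $\partial D$, gives a function $\gamma^\ap$ which is smooth in $(\ell,s)$ and vanishes at $\ell=0$. The other rescaled unknowns are smooth in $(\ell,y)$ as well. Since $\dta=\frac12\ell\partial_\ell$, they are bounded with all their derivatives. At $\ell=0$ we have, on $\partial D$,
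\[
\tilde\delta=H_*\lambda_0|\nabla T_2|^2>0,\qquad \tilde w=|\nabla T_2|^{-1}>0.
\]
We thus have an approximate solution. Proposition \ref{prop:NL} gives an exact solution for $0<t\leq t_1$, which differs from it by flat functions.

We next check the regularity at the origin. The map $(\ell,s)\mapsto\ell\varphi$ is a diffeomorphism up to $\ell=0$ when $x$ is written in polar coordinates, and it differs from the approximate one by a flat function. Hence $\Sigma$ is the graph of $T=\ell^2$, and $T-T^\ap$ vanishes to infinite order at $x=0$. Each derivative in $(t,x)$ costs at most a factor $\ell^{-2}$ in the rescaled variables. All derivatives of $u-u^\ap$, $P-P^\ap$ and $q-q^\ap$ therefore tend to zero at the impact point. We have obtained an impact solution, and its expansions follow from Proposition \ref{prop:formal} and Step 2 of its proof.

Since $p(0,0)>0$, the pressure is positive if $t_1$ is small. Near the origin $\dt\delta<0$, and $\delta(T(x),x)>0$ for $x\neq0$, so that $\delta>0$ whenever $t\leq T(x)$, $x\neq0$. Away from the origin $\delta>0$ by Assumption \ref{ass} (i). Hence the solution is admissible.

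Any other impact solution has the same Taylor series, by Proposition \ref{prop:formal}. In the variables of case (I), the two solutions are bounded with their derivatives and differ by flat functions. They coincide for small $t$ by Proposition \ref{prop:NL}, and afterwards by Theorem \ref{th2}.\hfill$\Box$

\section{Justification of Wagner's approximation}\label{sect:W}
We first show that the limit problem has a smooth solution for all times. We then use it to build an approximate solution with residual $O(\eps)$.

\subsection{The limit problem}
We use the following classical facts; see \cite{Friedman}. The problem \eqref{obst} has a unique solution, which is $C^{1,1}$ and decreases when the source $f-t$ increases. Its support is compact, by comparison with a radial solution, because $f\geq c|x|-C$. Near a free boundary point at which the source is positive and $\{\cW=0\}$ has positive density, the free boundary is smooth and $\cW$ is smooth up to it \cite{Caffarelli,KN}.

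\begin{lemma}\label{lem:W}
The triple $(\cI^0,u^0,P^0)$ is an impact solution for $\eps=0$ on every interval $[0,t_1]$.
\end{lemma}

\begin{proof}
{\bf Step 1.} Regularity in space.
Fix $t>0$ and recall that $\delta=f-t$. By the strong maximum principle and Hopf's lemma, $\cW>0$ on $\{\delta\leq0\}$. Hence $\delta>0$ on the free boundary. For $x_0\in\{\delta<0\}$ and $\vartheta>1$, convexity gives
\[
\vartheta^{-1}\delta(x_0+\vartheta(x-x_0))\geq\delta(x).
\]
The left-hand side is the source for $\vartheta^{-3}\cW(x_0+\vartheta(x-x_0))$, so this function is at most $\cW(x)$. Thus $\cI^0(t)$ is star-shaped with respect to a disc. Its complement contains a cone at each boundary point, and so its boundary is smooth.

\noindent{\bf Step 2.} Regularity in time.
Results of this type go back to Schaeffer \cite{Schaeffer}; we give a direct argument. Take $D=\cI^0(t)$. For $t'$ near $t$, we seek $\gamma\in C^{m,1/2}(\partial D)$ and a field $\mathbf a\in C^{m,1/2}(\overline D)$, vanishing on $\partial D$, such that
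\[
J(\nabla^\varphi\cdot\mathbf a-f\circ\varphi+t')=0,\qquad J(\nabla^\varphi)^\perp\cdot\mathbf a=0,\qquad \varphi=y+\chi\gamma\nu.
\]
The two left-hand sides define a smooth map into pairs of $C^{m-1,1/2}$ functions whose second component has mean zero.

We linearize at $(\gamma,\mathbf a)=(0,\nabla\cW)$. The linearized map gives the divergence and the curl of $\check{\mathbf a}=\dot{\mathbf a}-\chi\dot\gamma\,\partial_\nu\nabla\cW$. On $\partial D$ we have $\partial_\nu\nabla\cW=\delta\nu$, so that $\check{\mathbf a}=-\dot\gamma\delta\nu$. As $D$ is simply connected, the condition $\check{\mathbf a}\cdot\nu^\perp=0$ determines $\check{\mathbf a}\in C^{m,1/2}$ uniquely from arbitrary data, and then $\dot\gamma=-\check{\mathbf a}\cdot\nu/\delta$. The implicit function theorem therefore applies for every $m\geq2$.

The resulting field is the gradient of a function vanishing on the new boundary. This function is positive inside, since it is $C^2$ close to $\cW$ in the variable $y$ and $\delta>0$ near the boundary. By uniqueness it is $\cW(t',\cdot)$. Hence $\cW$ and the free boundary are smooth in $t>0$.

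\noindent{\bf Step 3.} The equations.
From $\Delta\cW=f-t$ we get $\nabla\cdot u^0=1$, and clearly $\dt u^0+\nabla P^0=0$. On $\Sigma$, the functions $\cW$, $\nabla\cW$ and $\dt\cW$ vanish. Differentiating the last two along $\dt+\sigma\partial_N$ gives $u^0=\delta\sigma N$ and $P^0=\delta\sigma^2$, which is \eqref{RH}. Hopf's lemma applied to $\dt\cW$ gives $\sigma>0$.

Finally, let $(T,u,P)$ be the solution given by Theorem \ref{th1} for $\eps=0$. For small $t$, the function $\int_{T(x)}^t(t-t')P\,{\rm d}t'$ is positive in $\{T<t\}$. By \eqref{int} and \eqref{RHT}, its gradient is $-\int_{T(x)}^tu\,{\rm d}t'$ and its Laplacian is $f-t$. Extended by zero, it solves \eqref{obst}, so it equals $\cW$. This gives the smoothness at the impact point.
\end{proof}

\subsection{Proof of Theorem \ref{th3}}
We work in case (I) with $\tau_0=\log t_1$. For \eqref{calm}, the ellipse $D=\{T_2<1\}$ does not depend on $\eps$. By Lemma \ref{lem:W}, the sets $\ell^{-1}\cI^0(\ell^2)$ form a smooth family for $0\leq\ell\leq\sqrt{t_1}$, starting from $D$. We choose $\varphi_0$ so that it maps $D$ onto them and is the identity at $\ell=0$. Let $\Xi^0$ be the pair $(W,P)$ associated with Wagner's solution.

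The left-hand sides of \eqref{level} do not depend on $\eps$, so the formal series depends smoothly on $\eps$. Borel's lemma with a parameter gives rescaled pairs $\Xi^{\rm B}_\eps$ which are smooth in $(\eps,\ell,y)$ for small $\ell$. The difference $\Xi^0-\Xi_0^{\rm B}$ is flat. With a cut-off function $\chi_0(\ell)$ supported where $\Xi^{\rm B}_\eps$ is defined and equal to $1$ near $\ell=0$, we put
\[
\Xi^\ap_\eps=\Xi^0+\chi_0(\ell)\,(\Xi^{\rm B}_\eps-\Xi^{\rm B}_0).
\]
The errors of $\Xi^\ap_\eps$ in \eqref{sys} and in $\Theta=0$ are smooth in $(\eps,\ell,y)$. They vanish to infinite order at $\ell=0$, and they vanish identically for $\eps=0$. Hence they are $O(\eps e^{\mu\tau})$ for every $\mu$, with all their derivatives in $(\tau,y)$.

After a correction of $\tilde u$ of the same size, we have an approximate solution on the whole of $I$, with bounds uniform in $\eps$ and with $[r_m^2]_\mu\leq C_{m,\mu}\eps^2$. For small $\eps$, Proposition \ref{prop:NL} gives an exact solution on $I$. It is an impact solution, as in the proof of Theorem \ref{th1}. By \eqref{bound} and \eqref{ell}, it differs from $\Xi^0$ by $O(\eps)$ in every $C^m$ norm. In particular the two contact lines are $O(\eps\ell)$ apart, and the stated estimates follow.

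It remains to prove admissibility. The function $p^0=P^0-\gr(f-t)$ is superharmonic, since $P^0$ is harmonic and $f$ is convex. On the contact line it equals $\delta(\sigma^2-\gr)$, and it is positive at the impact point. If $\sigma>\sqrt\gr$ on $(0,t_1]$, then $p^0$ has a positive lower bound, and so has $p^\eps$ for small $\eps$. Finally, $f>t$ on the contact line, hence outside it by convexity.\hfill$\Box$

\end{document}
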